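\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\trunc}{trunc}

\begin{document}
\title{Super duality and $q$-characters of orthosymplectic Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $q$-characters of all finite-dimensional irreducible
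modules of the Yangian of $\osp(M|2n)$, and prove the classification of
these modules conjectured by Molev and Ragoucy. The tool is a duality
with orthogonal Yangians of large rank. It preserves tensor product
multiplicities, and so carries the extended T-system to the super case.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem about a Yangian or a quantum affine algebra is to find
the $q$-characters of its finite-dimensional irreducible modules and the
relations among them. For Kirillov--Reshetikhin modules the answer is the
T-system, see \cite{KNS}. Mukhin and Young treated the much larger class
of snake modules in types A and B, obtaining a path formula \cite{MY1}
and the extended T-system \cite{MY2}, see also \cite{Nao}. They asked how
far this picture persists in other types. For an arbitrary irreducible
module there is a Kazhdan--Lusztig type algorithm, established in
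\cite{Nak} for types ADE and in \cite{KKO,FHOO} for type B.

For superalgebras less is known. Lu and Mukhin \cite{LM} developed
$q$-characters and extended T-systems for the Yangian of $\gl(m|n)$. In
the orthosymplectic case T-systems were proposed by Tsuboi \cite{T} on
the basis of the analytic Bethe ansatz. Molev classified the
finite-dimensional irreducible modules for $\osp(1|2n)$ and $\osp(2|2n)$
\cite{M1,M2}. For general $\osp(M|2n)$, Molev--Ragoucy \cite{MR} and
Molev \cite{M5} found necessary conditions on the highest weight,
conjectured that they are sufficient, and proved special cases. To our
knowledge no method for computing the irreducible characters in general
has been available.

\medskip

In this paper we solve both problems for all $M,n\geq1$. Let us describe
the construction. For a superspace $E$ consider
\[
V_E=E\oplus\C^M\oplus E^*.
\]
For $E=\C^{0|n}$ this is the vector representation of $\osp(M|2n)$, and
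for $E=\C^{N|0}$ it is that of $\so(M+2N)$. We define irreducible
Yangian modules $L_E(\bd)$ whose label $\bd$ does not involve $E$. We
then show that the $q$-character of $L_E(\bd)$ is given by universal
polynomials, and that the multiplicities in
$L_E(\bd)\otimes L_E(\bd')$ do not depend on $E$. Both can therefore be
computed for purely even $E$.

A finite-dimensional module on the super side usually corresponds to an
infinite-dimensional one on the even side. The latter lies in the Yangian
analogue of the affinized category $\mathcal O$ of \cite{MY3}. Its
$q$-character is a truncation of the $q$-character of a
finite-dimensional module whose Drinfeld polynomials contain long
strings. In this way the character problem for $\osp(M|2n)$ is reduced to
the known algorithms in types B and D. In the simplest examples the
module that appears is a snake module, and the path formula applies.

\medskip

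The idea of comparing an algebra with a superalgebra through two
restrictions of a larger superalgebra is the super duality of Cheng, Lam
and Wang \cite{CLW}. Quantum affine versions, for polynomial and
oscillator representations, appear in \cite{KL,KLO}. Approximation by
long strings goes back to \cite{HJ,HL}, and the locality principle behind
Proposition \ref{local} is, for quantum loop algebras, contained in
\cite{Ne}. The use of odd reflections in the classification is taken from
\cite{M3,MR,M5}. Our proof of sufficiency adapts the usual integrability
argument for Lie superalgebras.

We work with Yangians only, and do not treat quantum affine or
exceptional superalgebras. The question of \cite{MY2} about the remaining
ordinary Dynkin types is not addressed here.

\medskip

Section 2 collects the known results that we use. The modules $L_E(\bd)$
are defined in Section 3, and the main theorems are stated in Section 4.
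Section 5 contains an example. Restriction functors are studied in
Section 6 and used in Section 7 to prove the theorems. Appendix A gives
the proof of Proposition \ref{local}.

\section{Background}

\subsection{Orthosymplectic Yangians}
Let $V$ be a complex superspace of total dimension $D\geq3$, with nonzero
even part and a nondegenerate even supersymmetric form. Choose a
homogeneous basis $v_1,\dots,v_D$ in which $v_i$ pairs only with
$v_{i'}$, where $i'=D+1-i$. The order of the basis is \emph{standard} if,
among the first $r=\lfloor D/2\rfloor$ vectors, the odd ones come first.

The extended Yangian $X(V)$ \cite{AACFR} is generated by the coefficients
of series $t_{ij}(u)=\delta_{ij}+\sum_{s\geq1}t_{ij}^{(s)}u^{-s}$. These
form a matrix $T(u)$ subject to
\[
R(u-v)T_1(u)T_2(v)=T_2(v)T_1(u)R(u-v),\qquad
R(u)=1-\frac Pu+\frac Q{u-\kappa}.
\]
Here $P$ is the super permutation, $Q$ is its partial transpose, and
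$\kappa=\frac12\operatorname{sdim}V-1$. Signs are as in \cite{M4}. The
coproduct is $t_{ij}\mapsto\sum_pt_{ip}\otimes t_{pj}$. The Hopf algebra
$X(V)$ does not depend on the order of the basis. Modules are considered
up to change of parity.

We use the following facts, see \cite{AACFR,M4,FT}.
\begin{enumerate}[(X1)]
\item $X(V)$ contains $U(\osp(V))$. Under the adjoint action the span of
the $t_{ij}^{(s)}$, for fixed $s$, is a quotient of
$\operatorname{End}V$, and $t_{ij}^{(s)}$ has weight
$\epsilon_i-\epsilon_j$, where $\epsilon_{i'}=-\epsilon_i$. For any total
order on the generators, the ordered monomials span $X(V)$.
\item $T(u-\kappa)T^t(u)=c(u)\cdot1$ for a central series $c(u)$, where
$t$ is the transposition with respect to the form.
\item Let $V=E\oplus V'\oplus E^*$, where $E$ is spanned by an initial
segment of the basis and $V'\neq0$. The block $T_{EE}$ satisfies the
relations of the Yangian $Y(\gl(E))$. The entries of
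\[
T'=T_{V'V'}-T_{V'E}\,T_{EE}^{-1}\,T_{EV'}
\]
supercommute with those of $T_{EE}$. If $\dim V'\geq3$, then $T'$
satisfies the relations of $X(V')$.
\end{enumerate}

\subsection{Highest weights and $q$-characters}
A \emph{highest vector} is a nonzero vector killed by the $t_{ij}(u)$
with $i<j$, on which each $t_{ii}(u)$ acts by a series $\lambda_i(u)$.
For the standard order, every tuple
$\lambda=(\lambda_1,\dots,\lambda_{r+1})$ of series in
$1+u^{-1}\C[[u^{-1}]]$ is the highest weight of a unique irreducible
module $L(\lambda)$. Every finite-dimensional irreducible module is of
this form \cite{AMR,M1,M2,MR,M5}.

The diagonal entries $h_i(u)$ in the Gauss decomposition of $T(u)$
commute. If $L$ has finite-dimensional weight spaces, its
\emph{$q$-character} $\chi_q(L)$ is the formal sum of their joint
eigenvalues, counted with multiplicity. It is enough to record
$h_1,\dots,h_{r+1}$. The same definition applies to $Y(\gl(E))$, where
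$\chi_q$ is multiplicative on tensor products \cite{LM}. In the situation
of (X3), the $h_i$ indexed by $E$ are the Gauss series of $T_{EE}$, and
those indexed by $V'$ are the Gauss series of $T'$.

For a $Y(\gl(E))$-module $W$ and a series $f\in1+u^{-1}\C[[u^{-1}]]$, let
$f\otimes W$ be the twist of $W$ by $T(u)\mapsto f(u)T(u)$. Then
$\chi_q(f\otimes W)=[f]\chi_q(W)$, where $[f]$ stands for the tuple
$(f,\dots,f)$.

\subsection{The Drinfeld functor}
Let $\mathcal H_k$ be the degenerate affine Hecke algebra, generated by
the symmetric group $S_k$ and commuting elements $y_1,\dots,y_k$. Write
the evaluation action of $Y(\gl(E))$ on $E^*$ as $T(u)=1+\Omega/u$. For a
finite-dimensional $\mathcal H_k$-module $H$, the Drinfeld functor is
\begin{equation}\label{DF}
D_E(H)=H\otimes_{S_k}(E^*)^{\otimes k},\qquad
T(u)\mapsto\prod_{s=1}^k\Big(1+\frac{\Omega_{0s}}{u-y_s}\Big).
\end{equation}
This is the functor of \cite{D,A,LM}, written for the dual of the vector
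representation. It has the following properties.
\begin{enumerate}[(D1)]
\item $D_E$ is exact and takes induction products to tensor products.
\item Let $E=\C v_a\oplus E'$. The kernel in $D_E(H)$ of the matrix unit
$E_{aa}\in\gl(E)$ is $D_{E'}(H)$, and $t_{aa}(u)$ acts on it by $1$. This
is immediate from \eqref{DF}.
\item Let $E$ be purely even or purely odd, so that $Y(\gl(E))$ is an
ordinary Yangian. Then $D_E$ takes irreducible modules to irreducible
modules or zero. A finite-dimensional irreducible module of highest
weight $\lambda$ is isomorphic to $\lambda_1\otimes D_E(H)$ for some
irreducible $H$ \cite{D,A}.
\end{enumerate}

For $j\geq1$ and $a\in\C$, let $e_{j,a}$ be the class of the
one-dimensional $\mathcal H_j$-module on which $S_j$ acts by the sign and
$y_1$ acts by $a$. The sum of the Grothendieck groups of the
$\mathcal H_k$ is the polynomial ring $\Z[e_{j,a}]$, graded by
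$\deg e_{j,a}=j$ \cite{Ze,A}. Let $e_{j,a}(E)$ be the $q$-character of
the image of $e_{j,a}$ under $D_E$. That image is an evaluation module.
It is an exterior power if $E$ is even and a symmetric power if $E$ is
odd. For $E=\C^{N|0}$ the $e_{j,a}(E)$ with $j<N$ are fundamental
$q$-characters, so they are algebraically independent.

\subsection{Truncated $q$-characters}
Let $V$ be even and $\g=\so(V)$ simple. Then $X(V)$ is the tensor product
of its centre and the Drinfeld Yangian $Y(\g)$. The Cartan currents
$\xi_i(u)$ of $Y(\g)$ are shifted ratios of Gauss series \cite{AMR,JLM}.
Their joint eigenvalues are called \emph{$l$-weights}. For a given
central character, the $q$-character is determined by the $l$-weights.

Let long roots have square length $2$, and put
$b_{ij}=\frac12(\alpha_i,\alpha_j)$, so that $|b_{ij}|\leq1$. Define the
$l$-weight $A_{i,a}$ by
\[
(A_{i,a})_j(u)=\frac{u-a+b_{ij}}{u-a-b_{ij}}.
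\]
The irreducible $Y(\g)$-module $L(\psi)$ of highest $l$-weight $\psi$ has
finite-dimensional weight spaces if and only if all $\psi_i$ are rational
\cite{GTL,HZ}. Its $l$-weights then have the form
\begin{equation}\label{lw}
\gamma=\psi\,A_{i_1,a_1}^{-1}\cdots A_{i_d,a_d}^{-1},
\end{equation}
with uniquely determined factors. We call $d$ the \emph{depth} of
$\gamma$. The module is finite-dimensional if and only if
$\psi_i(u)=P_i(u+b_{ii})/P_i(u)$ for some polynomials $P_i$.

\begin{prop}\label{local}
Let $\psi$ and $\varphi$ be rational $l$-weights, and let $\gamma$ be as
in \eqref{lw}.
\begin{enumerate}[(i)]
\item If $\gamma$ occurs in $L(\psi)$, then each $a_s$ is at distance at
most $d$ from a pole of $\psi$.
\item If each $\varphi_{i_s}$ is regular and nonzero at $a_s$, then the
multiplicity of $\gamma$ in $L(\psi)$ equals that of $\varphi\gamma$ in
$L(\varphi\psi)$.
\end{enumerate}
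\end{prop}

The proof is in Appendix A. Write
$\psi_i=\prod_s(u-a_{is})/(u-c_{is})$. For a positive integer $K$ put
\[
(\varphi_K)_i=\prod_s\frac{u-c_{is}+K}{u-a_{is}-K}.
\]
Then $(\varphi_K\psi)_i$ is a product of factors $(u-z+K)/(u-z)$, so
$L(\varphi_K\psi)$ is finite-dimensional. Let $\trunc_K$ delete the terms
that involve some $A_{i,a}^{-1}$ with $|a|>K/2$. Suppose the zeros and
poles of $\psi$ have modulus at most $C$. Proposition \ref{local} gives
\begin{equation}\label{trunc}
\chi_q(L(\psi))=\varphi_K^{-1}\trunc_K\chi_q(L(\varphi_K\psi))
\quad\text{in depth $\leq d$, whenever } K>2(C+d).
\end{equation}

\section{The modules $L_E(\bd)$}

Fix $M\geq1$ and put $m=\lfloor M/2\rfloor$. For a nonzero superspace $E$
let $V_E=E\oplus\C^M\oplus E^*$, where $\C^M$ is even and has a fixed
ordered basis. We call the indices belonging to $\C^M$ the \emph{middle}
indices.

\begin{defn}
A \emph{datum} is a triple $\bd=(H,f,\mu)$. Here $H$ is an irreducible
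$\mathcal H_k$-module for some $k\geq0$, and $f$ and the entries of
$\mu=(\mu_1,\dots,\mu_{m+1})$ are series in $1+u^{-1}\C[[u^{-1}]]$ such
that all ratios $\mu_j/f$ are rational.
\end{defn}

For every $E$ the module $D_E(H)$ is irreducible or zero, see \cite{LM}
or Lemma \ref{recog} below. If it is zero, we set $L_E(\bd)=0$. Otherwise
let $\lambda_E$ be the highest weight of $f\otimes D_E(H)$ for the
standard order, and set
\[
L_E(\bd)=L(\lambda_E,\mu).
\]
This is an irreducible $X(V_E)$-module. We write $L_{N|n}(\bd)$ when
$E=\C^{N|n}$. Thus $L_{0|n}(\bd)$ is a module for the Yangian of
$\osp(M|2n)$, and $L_{N|0}(\bd)$ is a module for the Yangian of
$\so(M+2N)$.

\section{Super duality}

\subsection{Main results}
Below, $\nu$ runs over tuples of eigenvalues of the Gauss series with
middle indices, and $[\nu]$ is the corresponding formal symbol.

\begin{thm}\label{dual}
The modules $L_E(\bd)$ have finite-dimensional weight spaces. Moreover:
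\begin{enumerate}[(i)]
\item For each datum $\bd=(H,f,\mu)$ there are unique polynomials
$p_{k,\nu}\in\Z[e_{j,a}]$, homogeneous of degree $k$, such that for every
$E$
\begin{equation}\label{univ}
\chi_q(L_E(\bd))=[f]\sum_{k,\nu}p_{k,\nu}\big(e_{j,a}(E)\big)\,[\nu].
\end{equation}
\item There are nonnegative integers $c_{\bd,\bd'}^{\bd''}$ such that for
every $E$
\[
\chi_q\big(L_E(\bd)\otimes L_E(\bd')\big)
=\sum_{\bd''}c_{\bd,\bd'}^{\bd''}\,\chi_q(L_E(\bd'')).
\]
\end{enumerate}
\end{thm}

Now let $n\geq1$ and $V=V_{\C^{0|n}}$, with the standard order. Define
$M_0\in\{1,2\}$ by $M_0\equiv M\bmod2$. Let $F$ be the span of the first
$\ell=n+(M-M_0)/2$ basis vectors.

\begin{thm}\label{class}
The $X(V)$-module $L(\lambda_1,\dots,\lambda_{n+m+1})$ is
finite-dimensional if and only if the following three conditions hold.
\begin{enumerate}[(a)]
\item The irreducible $Y(\gl(F))$-module $W$ of highest weight
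$(\lambda_1,\dots,\lambda_\ell)$ is finite-dimensional.
\item If $M\geq3$, the irreducible $X(\C^M)$-module of highest weight
$(\lambda_{n+1},\dots,\lambda_{n+m+1})$ is finite-dimensional.
\item Reorder the basis of $F$ by moving $v_n$ to the end, and let
$\tilde\lambda$ be the last component of the new highest weight of $W$.
Then the irreducible $X(\C^{M_0|2})$-module of highest weight
$(\tilde\lambda,\lambda_{\ell+1},\dots,\lambda_{n+m+1})$ is
finite-dimensional.
\end{enumerate}
In that case the module is isomorphic to $L_{0|n}(\bd)$ for some datum
$\bd$.
\end{thm}

Each of these is an explicit condition on ratios of components of the
highest weight. For (a) see \cite{Zh}, for (b) see \cite{AMR}, and for
(c) see \cite{M1,M2}, with $\tilde\lambda$ computed by the odd
reflections of \cite{M3}. All we need from these criteria is that, in
each of the three cases, the ratios of the components are rational.
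Theorem \ref{class} is the classification conjectured in \cite{MR,M5}.
Theorems \ref{dual} and \ref{class} are proved in Section 7.

\subsection{Irreducible characters}

\begin{thm}\label{char}
Let $L$ be a finite-dimensional irreducible module for the Yangian of
$\osp(M|2n)$, and write $L=L_{0|n}(\bd)$. Then $\chi_q(L)$ is given by
\eqref{univ} with $E=\C^{0|n}$, and $p_{k,\nu}$ is found as follows.
Choose $N>\max(k,2)$, and let $\psi$ be the highest $l$-weight of
$L_{N|0}(\bd)$.
\begin{enumerate}[(1)]
\item Compute the $q$-character of the finite-dimensional
$Y(\so(M+2N))$-module $L(\varphi_K\psi)$ by the Kazhdan--Lusztig type
algorithm of type B or D.
\item Apply \eqref{trunc} to obtain the part of $\chi_q(L_{N|0}(\bd))$
indexed by $(k,\nu)$.
\item Divide it by $[f][\nu]$ and write the result as a polynomial in the
fundamental $q$-characters $e_{j,a}(\C^{N|0})$. This polynomial is
$p_{k,\nu}$.
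\end{enumerate}
\end{thm}

\begin{proof}
The datum $\bd$ exists by Theorem \ref{class}. The algorithm in (1)
computes the $q$-characters of all finite-dimensional irreducible modules
of the quantum loop algebra, by \cite{Nak} in type D and \cite{KKO,FHOO}
in type B. By \cite{GTL} these are also the $q$-characters for the
Yangian. The part indexed by $(k,\nu)$ involves finitely many weights, so
it has bounded depth and \eqref{trunc} applies. Step (3) is \eqref{univ}
for $E=\C^{N|0}$.
\end{proof}

The whole computation is finite, because \S\ref{pfclass} confines the
weights of $L$ to a finite set determined by the highest weight. For
ordinary characters the passage from $\so(M+2N)$ to $\osp(M|2n)$ is
simply the replacement of each Schur polynomial
$s_\rho(x_1,\dots,x_N)$ by $s_{\rho'}(y_1,\dots,y_n)$, where $\rho'$ is
the conjugate partition.

\subsection{The extended T-system}
Let $M=2m+1$. Label the nodes of the Dynkin diagram $B_{m+N}$ by their
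distance from the short node, so that a dominant monomial $\pi$ makes
sense for all large $N$. Extend the irreducible module of highest
monomial $\pi$ to $X(V_{\C^{N|0}})$ by requiring $\lambda_1=1$. By (D3)
it is $L_{N|0}(\bd)$ for a datum $\bd=(H,1,\mu)$. By (D2), increasing $N$
with $\bd$ fixed only adds components equal to $1$ at the front of the
highest weight. So the same $\bd$ represents $\pi$ for all large $N$,
once the overall shift of spectral parameters is fixed at the short node.
Put
\[
\mathbf S(\pi)=L_{0|n}(\bd).
\]

Let $(i_t,k_t)_{1\leq t\leq p}$, $p\geq2$, be a snake in the sense of
\cite[\S3]{MY2}, and put $\pi_{[a,b]}=\prod_{t=a}^bY_{i_t,k_t}$. For
large $N$ the snake is prime, and its two neighbouring snakes do not
depend on $N$. Let $\pi_{\mathbb X}$ and $\pi_{\mathbb Y}$ be their
monomials.

\begin{cor}
For the Yangian of $\osp(2m+1|2n)$,
\[
\chi_q\big(\mathbf S(\pi_{[1,p-1]})\otimes\mathbf S(\pi_{[2,p]})\big)
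=\chi_q\big(\mathbf S(\pi_{[1,p]})\otimes\mathbf S(\pi_{[2,p-1]})\big)
+\chi_q\big(\mathbf S(\pi_{\mathbb X})\otimes\mathbf S(\pi_{\mathbb Y})\big).
\]
Each tensor product on the right is irreducible or zero.
\end{cor}

\begin{proof}
By \cite[Theorem 4.1]{MY2} and \cite{GTL}, this relation holds for
$E=\C^{N|0}$ and all large $N$, with both products on the right
irreducible. That determines the constants of Theorem \ref{dual}(ii) for
the three products. Now take $E=\C^{0|n}$.
\end{proof}

The modules $\mathbf S(\pi)$ are in general infinite-dimensional. Snakes
are related to finite-dimensional modules in a different way, which we
now illustrate.

\section{An example for $\osp(1|2n)$}

Let $M=1$, and consider the highest weight with
$\lambda_1=\dots=\lambda_n=f$ and $\lambda_{n+1}/f=P(u+1)/P(u)$. The
module is finite-dimensional \cite{M1}, and its datum has $k=0$. Suppose
the roots of $P$ are simple and congruent modulo $\Z$.

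On the even side, $\psi$ is supported at the short node $N$, where it
equals $P(u)/P(u+1)$ up to a shift. In the notation of \cite{MY2},
\[
\psi=\prod_{c\in S}Y_{N,4c+1}^{-1}\,Y_{N,4c+3}^{-1}
\]
for a set $S\subset\Z$ with $\deg P$ elements. Take for $\varphi$ one
long string $\prod_{|j|\leq K}Y_{N,2j+1}$. The second indices of
successive factors of $\varphi\psi$ differ by $2$ modulo $4$, so
$L(\varphi\psi)$ is a snake module. By Proposition \ref{local} and
Theorem \ref{dual}, the $q$-character of our module is therefore obtained
from the sum over non-overlapping paths in \cite{MY1}.

For instance, let $\deg P=1$. In degrees $0,1,2$ the paths give the
$\gl(N)$-characters $1$, $s_{(1)}$ and $s_{(2)}+s_{(1,1)}$. For $n=1$
these become $1$, $y$ and $y^2$, the three weights of the vector
representation of $\osp(1|2)$.

\section{Restriction}

\subsection{Top subspaces}
\begin{lem}\label{top}
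Let $L$ be an irreducible $X(V)$-module with a highest vector $w$ of
highest weight $\lambda$, for some order of the basis.
\begin{enumerate}[(i)]
\item Let $V=\C v_1\oplus V_1\oplus\C v_{1'}$ with $\dim V_1\geq3$. Let
$L^+$ be the sum of the weight spaces on which the coefficient of
$\epsilon_1$ is the same as on $w$. The $t_{ij}(u)$ with $1<i,j<1'$ make
$L^+$ an irreducible $X(V_1)$-module of highest weight
$(\lambda_2,\lambda_3,\dots)$. The series $t_{11}(u)$ acts on $L^+$ by
$\lambda_1(u)$.
\item Let $V=V_E$. Let $L^\flat$ be the sum of the weight spaces whose
weight differs from that of $w$ by an element of the root lattice of
$\gl(E)$. Then $L^\flat$ is an irreducible $Y(\gl(E))$-module, and each
middle series $t_{jj}(u)$ acts on it by a scalar.
\item If $L^\flat$ is finite-dimensional, then for any other order of the
basis of $E$ the highest vector of $L^\flat$ is a highest vector of $L$.
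\end{enumerate}
\end{lem}

\begin{proof}
We prove (ii). Grade $X(V)$ and $L$ by an element of the Cartan
subalgebra on which the $\epsilon_i$ are constant along $E$ and otherwise
strictly decreasing. Then $L^\flat$ is the component of highest degree,
so the generators of positive degree kill it. Order the generators by
degree. By (X1), any subspace $W\subset L^\flat$ stable under the
generators of degree zero satisfies $X(V)W\cap L^\flat=W$. So these
generators act irreducibly on $L^\flat$.

The generators of degree zero are the entries of $T_{EE}$ and
$T_{E^*E^*}$ and the middle $t_{jj}$. The central series $c(u)$ acts on
$L$ by a scalar. Since $t_{bp}$ kills $L^\flat$ for $b$ in $E$ and $p$
outside $E$, the $E^*E^*$ block of (X2) expresses $T_{E^*E^*}$ on
$L^\flat$ through $T_{EE}$ and $c(u)$. On $L^\flat$ we have
$T'=T_{V'V'}$, so by (X3) the middle $t_{jj}$ commute there with
$T_{EE}$. They act on $w$ by scalars. Hence $T_{EE}$ generates $L^\flat$
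from $w$, and they act by scalars on all of $L^\flat$. This proves (ii).

For (i), argue in the same way with the grading by $\epsilon_1$. On $L^+$
the inner block of $T$ equals the matrix $T'$ of (X3). So it satisfies
the relations of $X(V_1)$ and commutes with $t_{11}$, while $t_{1'1'}$ is
determined by (X2).

In (iii), the highest vector of $L^\flat$ for the new order spans its
weight space in $L$. No weight of $L$ is higher for that order. So it is
a highest vector of $L$.
\end{proof}

The proof of (i) also applies to $Y(\gl(E))$, with $E^*$ omitted.

\subsection{Polynomial modules}
Fix a series $f$. Let $L$ be a module over $Y(\gl(E))$ or $X(V_E)$, and
let $\gl(E)$ act on it through the coefficient of $u^{-1}$ in
$f(u)^{-1}T_{EE}(u)$.

\begin{defn}
The module $L$ is \emph{$f$-polynomial} if
\begin{enumerate}[(P1)]
\item as a $\gl(E)$-module, $L=\bigoplus_{k\geq0}L_k$, where $L_k$ is a
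direct sum of summands of $(E^*)^{\otimes k}$;
\item for each basis vector $v_a$ of $E$, the series $t_{aa}(u)$ acts by
$f(u)$ on the kernel of $E_{aa}$.
\end{enumerate}
We call $L_k$ the part of \emph{degree} $k$.
\end{defn}

The module $(E^*)^{\otimes k}$ is completely reducible, and its summands
are Schur functors of $E^*$ \cite{BR}. Hence subquotients of
$f$-polynomial modules are $f$-polynomial. By (D2), $f\otimes D_E(H)$ is
$f$-polynomial.

Let $E=\C v_a\oplus E'$ with $E'\neq0$, and put $v_a$ first in the basis.
For an $f$-polynomial module $L$ define
\[
\res L=\ker E_{aa}.
\]
The eigenvalues of $E_{aa}$ on $L$ are nonpositive. So $t_{ap}$ for
$p\neq a$, and $t_{pa'}$ for $p\neq a'$, kill $\res L$. By (X3), $\res L$
is therefore an $f$-polynomial module for $E'$. The remaining Gauss
series act on it in the same way whether they are formed for $E$ or for
$E'$.

The functor $\res$ is exact and preserves degrees. The same vanishing,
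applied to the coproduct, shows two more things. The tensor product of an
$f$-polynomial and an $f'$-polynomial module is $ff'$-polynomial, and
$\res(L\otimes L')=\res L\otimes\res L'$.

For a coordinate subspace $E'\subset E$ we write $\res_{E'}$ for the
iterated restriction. Let $E_0$ be the even part of $E$. A Schur functor
of degree $k$ does not vanish on a space of dimension at least $k$.
Therefore
\begin{equation}\label{faith}
\text{if $\dim E_0\geq k$, then $\res_{E_0}$ kills no summand of
$(E^*)^{\otimes k}$.}
\end{equation}

\begin{lem}\label{recog}
\begin{enumerate}[(i)]
\item If $H$ is irreducible, then $D_E(H)$ is irreducible or zero.
\item Let $W$ be a finite-dimensional irreducible $f$-polynomial
$Y(\gl(E))$-module of degree $k<\dim E_0$. Then $W\cong f\otimes D_E(H)$
for some irreducible $\mathcal H_k$-module $H$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose $\dim E_0\geq k$ and $E_0\neq0$. By \eqref{faith}, every
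composition factor of $D_E(H)$ has nonzero restriction to $E_0$. By (D2)
and (D3), the restriction of $D_E(H)$ has length at most one. So $D_E(H)$
has length at most one. In general, enlarge $E_0$ and then restrict,
using Lemma \ref{top}(i).

(ii) By \eqref{faith} and Lemma \ref{top}(i), $\res_{E_0}W$ is
irreducible. Since $k<\dim E_0$, its highest vector is killed by the
first diagonal matrix unit. By (P2), the first component of its highest
weight is $f$. So by (D3) it is $f\otimes D_{E_0}(H)$ for some
irreducible $H$. For the standard order, $W$ and $f\otimes D_E(H)$ now
have the same highest weight: $f$ in each odd position, followed by the
highest weight of $f\otimes D_{E_0}(H)$.
\end{proof}

\begin{prop}\label{resL}
The module $L_E(\bd)$ is $f$-polynomial, and
$\res_{E'}L_E(\bd)\cong L_{E'}(\bd)$.
\end{prop}

\begin{proof}
If $D_E(H)=0$, then $D_{E'}(H)=0$ and there is nothing to prove.
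Otherwise let $L=L_E(\bd)$. By Lemma \ref{top}(ii),
$L^\flat=f\otimes D_E(H)$. By (X1), $L$ is spanned by products of
generators of negative degree applied to $L^\flat$. Under $\gl(E)$ these
generators span quotients of sums of copies of $\C$, $E^*$ and
$E^*\otimes E^*$. So $L$ is a quotient of a sum of tensor powers of
$E^*$, which gives (P1).

Now put a basis vector $v_a$ first, and let $E=\C v_a\oplus E'$. By Lemma
\ref{top}(ii) and (iii), the highest vector $w$ of $L^\flat$ for this
order is a highest vector of $L$, with the same middle components $\mu$.
The largest eigenvalue of $E_{aa}$ on $L$ is attained on $w$.

If $E_{aa}w\neq0$, then $\ker E_{aa}=0$, and $D_{E'}(H)=0$ by (D2). If
$E_{aa}w=0$, then $\ker E_{aa}=L^+$. By (D2), $w$ is then the highest
vector of $f\otimes D_{E'}(H)$, and $t_{aa}(u)w=f(u)w$. Lemma
\ref{top}(i) shows that $t_{aa}(u)$ acts on $L^+$ by $f(u)$ and that
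$L^+\cong L_{E'}(\bd)$. Applying this to each basis vector in turn gives
(P2) and the statement on restriction.

If $\dim E=1$, only (P2) is in question. It follows by restriction from a
larger $E$.
\end{proof}

\section{Proofs of Theorems \ref{dual} and \ref{class}}

\subsection{Proof of Theorem \ref{dual}}
Fix $k$. Call $E$ \emph{large} if $\dim E_0>\max(k,2)$. Any two
superspaces are coordinate subspaces of one large superspace.

Let $E$ be large and $L=L_E(\bd)$. For a weight $\beta$ of $\so(M)$, let
$L_{k,\beta}$ be the $\beta$-weight space of $L_k$. It is a
$Y(\gl(E))$-module. By Proposition \ref{resL}, its restriction to $E_0$
is a sum of finitely many weight spaces of $L_{E_0}(\bd)$. The latter
module has a rational highest $l$-weight, so this restriction is
finite-dimensional. By \eqref{faith}, $L_{k,\beta}$ contains only
finitely many irreducible $\gl(E)$-summands. So it is finite-dimensional.
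By restriction, the same holds for every $E$. This proves the first
assertion.

\smallskip
(i) Let $E$ be large. By (X3), the middle Gauss series commute with
$T_{EE}$. Their generalized eigenspace $L_{k,\nu}\subset L_k$ is thus a
finite-dimensional $f$-polynomial $Y(\gl(E))$-module of degree $k$. By
Lemma \ref{recog}(ii), its composition factors are
$f\otimes D_E(H_1),\dots,f\otimes D_E(H_s)$ for some irreducible
$\mathcal H_k$-modules $H_1,\dots,H_s$. Put
\[
p_{k,\nu}=[H_1]+\dots+[H_s]\in\Z[e_{j,a}].
\]
Let $E'\subset E$ be any nonzero coordinate subspace. The functor
$\res_{E'}$ is exact and does not change the action of the middle Gauss
series. By Proposition \ref{resL} and (D2), the module
$L_{E'}(\bd)_{k,\nu}$ therefore has a filtration with quotients
$f\otimes D_{E'}(H_i)$. By (D1) its $q$-character is
$[f]\,p_{k,\nu}(e_{j,a}(E'))$.

Taking $E'=\C^{N|0}$ with $N>k$ shows that $p_{k,\nu}$ is determined by
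this property, because the $e_{j,a}(E')$ with $j\leq k$ are algebraically
independent. In particular it does not depend on the large superspace
chosen. This proves \eqref{univ}.

\smallskip
(ii) Let $E$ be large. The module $L_E(\bd)\otimes L_E(\bd')$ is
$ff'$-polynomial. Its weight spaces are finite-dimensional and its
weights are bounded above. So its $q$-character is a locally finite sum
of $q$-characters of irreducible highest weight subquotients $L''$.

Suppose the highest vector of $L''$ has degree at most $k$. Then
$(L'')^\flat$ is finite-dimensional. By Lemmas \ref{top}(ii) and
\ref{recog}(ii), it is $ff'\otimes D_E(H'')$ for an irreducible $H''$.
Let $\mu''$ consist of the middle components of the highest weight. The
module $\res_{E_0}L''$ is irreducible with finite-dimensional weight
spaces, so the ratios $\mu''_j/ff'$ are rational. Thus $L''=L_E(\bd'')$
for the datum $\bd''=(H'',ff',\mu'')$. Let $c_{\bd,\bd'}^{\bd''}$ be its
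multiplicity.

The other subquotients have no vectors of degree at most $k$. Since
$\res_{E'}$ is exact and respects tensor products, Proposition \ref{resL}
gives the required identity for every $E'\subset E$, in degrees at most
$k$. For a large even $E'$, the modules $L_{E'}(\bd'')$ that occur are
nonzero and pairwise non-isomorphic. So the multiplicities do not depend
on $E$. As $k$ was arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem \ref{class}}\label{pfclass}
Let $L=L(\lambda)$. We first locate the three modules inside $L$.

Write $V=F\oplus\C^{M_0}\oplus F^*$ and apply Lemma \ref{top}(ii), with
$F$ and $M_0$ in place of $E$ and $M$. This identifies the module $W$ of
(a) with a subspace of $L$. Applying Lemma \ref{top}(i) $n$ times does
the same for the module of (b). If (a) holds, Lemma \ref{top}(iii) gives
a highest vector of $L$ for the order used in (c). Applying Lemma
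\ref{top}(i) $\ell-1$ times then identifies the module of (c) with a
subspace of $L$. In particular the three conditions are necessary.

Now assume (a), (b) and (c). By (a), the irreducible
$Y(\gl(\C^{0|n}))$-module of highest weight $(\lambda_1,\dots,\lambda_n)$
is finite-dimensional. By (D3) it is $\lambda_1\otimes D_{\C^{0|n}}(H)$
for some irreducible $H$. All ratios $\lambda_i/\lambda_1$ are rational:
this follows from (a) and (b) if $M\geq3$, and from (a) and (c) if
$M\leq2$. Hence $L=L_{0|n}(\bd)$ for a datum $\bd$. By Theorem
\ref{dual}, the weight spaces of $L$ are finite-dimensional. It remains
to show that there are finitely many weights.

The even part of $\osp(M|2n)$ is $\spp(2n)\oplus\so(M)$. Let $\alpha$ be
one of its simple roots, and let $x_{-\alpha}$ be the negative root
vector. By (X1), $\operatorname{ad}x_{-\alpha}$ is locally nilpotent on
$X(V)$. So the vectors on which $x_{-\alpha}$ acts nilpotently form a
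submodule of $L$.

This submodule is nonzero. It contains the module of (a) if
$\alpha=\epsilon_i-\epsilon_{i+1}$ with $i<n$, the module of (b) if
$\alpha$ is a root of $\so(M)$, and the module of (c) if
$\alpha=2\epsilon_n$. Since $L$ is irreducible, $x_{-\alpha}$ is locally
nilpotent on $L$. The positive root vectors are locally nilpotent as
well. So the set of weights of $L$ is invariant under the Weyl group of
$\spp(2n)\oplus\so(M)$.

This group contains the element that negates
$\epsilon_1,\dots,\epsilon_n$. The sum of the coefficients of these
$\epsilon_i$ is bounded above on the weights of $L$, and hence also
below. So only finitely many degrees $k$ occur. By (P1), each degree
allows finitely many $\gl(n)$-weights.

Finally, by (X1), every $\so(M)$-weight of $L_k$ lies below the sum of
the highest $\so(M)$-weight and at most $k$ weights of $\C^M$. A set of
weights which is invariant under the Weyl group and lies below finitely
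many weights is finite. Therefore $L$ has finitely many weights. \qed

\appendix
\section{Locality of $q$-characters}

We prove Proposition \ref{local}. Let $x_i^\pm(u)$ and $\xi_i(u)$ be the
Drinfeld currents of $Y(\g)$. On each weight space of a module with
finite-dimensional weight spaces they are rational functions of $u$
\cite{GTL}. For a germ $g$ of a holomorphic function at a point $a$, put
\[
x_i^\pm(g)=\Res_{u=a}\,g(u)\,x_i^\pm(u).
\]
On a given weight space this depends only on a finite jet of $g$. Every
Drinfeld generator $x^\pm_{i,r}$ acts there as a finite sum of such
operators.

Finitely many jets can be interpolated by a polynomial. So the defining
relations of $Y(\g)$ give
\begin{align}
[x_i^+(g),x_j^-(g')]&=\delta_{ij}\Res_{u=a}\,g(u)g'(u)\xi_i(u),
\label{R1}\\
\xi_j(u)\,x_i^\pm(g)\,\xi_j(u)^{-1}
&=x_i^\pm\Big(z\mapsto g(z)\,(A_{i,z})_j(u)^{\pm1}\Big).
\label{R2}
\end{align}
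In \eqref{R1} both germs are at $a$. Operators $x^+$ and $x^-$ with germs
at different points commute. By \eqref{R2}, $x_i^\pm(g)$ multiplies
generalized $l$-weights by $A_{i,a}^{\pm1}$.

Let $w$ be the highest vector of $L(\psi)$. It follows that the
generalized $l$-weight space of $\gamma$ is spanned by the vectors
\begin{equation}\label{mon}
x^-_{i_d}(g_d)\cdots x^-_{i_1}(g_1)\,w,
\end{equation}
where $g_s$ is a germ at $a_s$ and the pairs $(i_s,a_s)$ are taken in all
possible orders.

\smallskip
(i) It is enough to show that if \eqref{mon} is nonzero, then $a_d$ is a
pole of $\psi_{i_d}$ or is at distance at most $1$ from one of
$a_1,\dots,a_{d-1}$. Suppose neither holds. Let $W$ be the span of all
vectors obtained from $w$ by lowering operators with germs at
$a_1,\dots,a_{d-1}$.

By \eqref{R1} and \eqref{R2}, $W$ is stable under all raising operators.
By \eqref{R2}, $\xi_{i_d}(u)$ is regular at $a_d$ on $W$. So by
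\eqref{R1}, $x^-_{i_d}(g_d)$ commutes on $W$ with all raising operators.
Hence $x^-_{i_d}(g_d)W$ is stable under the raising operators and has no
component of highest weight. Since $L(\psi)$ is irreducible, this space
is zero. That is a contradiction.

\smallskip
(ii) Since $L(\psi)$ is irreducible, the multiplicity of $\gamma$ is the
rank of the pairing between the expressions \eqref{mon} and the products
of $d$ raising operators with germs at the same points. This pairing is
computed by moving the raising operators to the right. The computation
uses only \eqref{R1}, \eqref{R2} and the action on $w$.

In $L(\varphi\psi)$, consider the operators
\[
x^-_{i_s}(g),\qquad x^+_{i_s}(g/\varphi_{i_s}),\qquad
\xi_j(u)/\varphi_j(u),
\]
for germs $g$ at $a_s$. They satisfy \eqref{R1} and \eqref{R2}, and they
act on the highest vector in the same way as the operators
$x^-_{i_s}(g)$, $x^+_{i_s}(g)$, $\xi_j(u)$ act on $w$. By hypothesis,
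$g\mapsto g/\varphi_{i_s}$ is a bijection on germs at $a_s$. So the
pairings for $\gamma$ in $L(\psi)$ and for $\varphi\gamma$ in
$L(\varphi\psi)$ have the same rank. \qed

\end{document}
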